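\documentclass[12pt]{article}
\usepackage{enumerate,amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Qss}{Q_{\mathrm{ss}}}
\newcommand{\val}{\mathrm{val}^*}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{The quantum capacity with symmetric side channels is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quantum capacity of a channel assisted by symmetric side channels
is additive and has a single-letter formula, but the formula contains
auxiliary quantum systems of unrestricted dimension. We prove that no
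algorithm approximates this capacity for finite-dimensional channels
within any fixed additive error. Hence no computable bound on the
auxiliary dimensions exists, even for approximate optimizers.
Uncomputability is also proved for the entanglement-assisted capacity of
a classical channel with a state known to the sender, for the rate of
the quantum one-time pad, and for the quantum intrinsic information.
\end{abstract}

\tableofcontents

\section{Introduction}

A capacity problem of classical information theory is usually regarded
as solved once a single-letter formula is found. Such a formula may
contain an auxiliary random variable, but Carath\'eodory's theorem
typically bounds its range, so that the capacity can be calculated to
any precision. Several problems of quantum information theory also have
single-letter solutions. There the auxiliary variable becomes a quantum
system, and the classical argument no longer bounds its size.

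A basic example is the quantum capacity with symmetric side channels,
$\Qss$, introduced by Smith, Smolin and Winter \cite{SSW}. It is an
additive and convex upper bound on the quantum capacity, and it led to
the discovery of superactivation \cite{SY}. The question of bounding the
auxiliary dimension, and thereby of computing $\Qss$, goes back to
\cite{SSW}. The same difficulty arises for entanglement-assisted
communication with side information at the sender \cite{D}, the quantum
one-time pad \cite{BO} and the quantum intrinsic information
\cite{CEHHOR}. Beigi and Gohari \cite{BG} studied it as a general
problem and showed that conditioning on a quantum system cannot always
be replaced by classical conditioning.

Recently Ahmed and Smith \cite{AS} showed that no finite dimension
suffices to attain the infimum defining the squashed entanglement. A
result of that kind leaves open the possibility of approximation with a
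computable rate of convergence. Nonlocal games have been used to obtain
undecidability for multiple access channels with entangled senders
\cite{LALS} and for a one-shot zero-error capacity \cite{BMZ}. We borrow
from this line of work the idea of placing a game inside a channel. As
far as we know, computability has remained open for each of the four
quantities in the preceding paragraph.

Our main result, Theorem \ref{main}, shows that approximating $\Qss$
within any constant is as hard as the halting problem. The source of
undecidability is the theorem $\mathrm{MIP}^*=\mathrm{RE}$
\cite{JNVWY}. The passage from games to capacities uses an identity
studied by Holevo and Shirokov \cite{HS}: a channel is treated together with its
complement, and the two are linked by the identity for their mutual
informations. Only the finite-dimensional form of the
identity is needed. It turns $\Qss$ into a difference of conditional
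entropies of two complementary outputs. The main new step shows that
complementarity is no restriction here: up to an explicit affine change,
the same difference for \emph{any} two outputs of a channel is realized
exactly by a complementary pair.

Section 2 recalls the quantities involved. In Section 3 a nonlocal game
is encoded in two conditional entropies. The reduction to complementary
channels is given in Section 4, and the main theorem in Section 5.
Section 6 treats the other three quantities. A lemma on strategies is
proved in the Appendix.

\section{Coherent information with a side channel}

All Hilbert spaces below are finite-dimensional.\footnote{Logarithms are
taken to base $2$. When a channel is the input or output of an algorithm,
it is specified by a Stinespring isometry with algebraic entries.}
We write $H(A)$ for the von Neumann entropy of a system,
$H(A|F)=H(AF)-H(F)$ for the conditional entropy, $I(A:F)$ for the mutual
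information, $H(\rho\|\sigma)$ for the relative entropy and $h_2$ for
the binary entropy. If $\tau_A$ is the maximally mixed state, then
\begin{equation}\label{deficit}
\log\dim\Hs_A-H(A|F)=H(\rho_{AF}\|\tau_A\otimes\rho_F).
\end{equation}

An isometry $V\colon\Hs_A\to\Hs_B\otimes\Hs_E$ defines complementary
channels $\Phi(\rho)=\Tr_EV\rho V^*$ and
$\widetilde\Phi(\rho)=\Tr_BV\rho V^*$. Let $R$ purify the input $\rho$.
The mutual informations $I(\rho,\Phi)=I(R:B)$ and
$I(\rho,\widetilde\Phi)=I(R:E)$ satisfy (see \cite{HS})
\begin{equation}\label{identity}
I(\rho,\Phi)+I(\rho,\widetilde\Phi)=2H(\rho).
\end{equation}
The coherent information is
$I_c(\rho,\Phi)=I(\rho,\Phi)-H(\rho)=H(B)-H(E)$.

The \emph{symmetric channel} $\mathcal A_d$ is defined by the inclusion
of the symmetric subspace into $\mathbb C^d\otimes\mathbb C^d$. It
coincides with its complement and has zero quantum capacity. The capacity
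$\Qss(\Phi)$ is the optimal rate of quantum communication through $\Phi$
when symmetric channels of arbitrary dimension are free. For an input
state $\rho$ put
\begin{equation}\label{fixed}
\Qss(\rho,\Phi)=\sup_{\rho_{ARF}}\tfrac12\,[\,I(R:BF)-I(R:EF)\,].
\end{equation}
Here the supremum is over all extensions of $\rho$, possibly mixed, with
$R,F$ of arbitrary finite dimensions, and the informations are evaluated
after applying $V$. It is proved in \cite{SSW} that
\begin{gather}
\Qss(\Phi)=\sup_d\max_\rho I_c(\rho,\Phi\otimes\mathcal A_d)
=\sup_\rho\Qss(\rho,\Phi),\label{ssw}\\
\Qss(\Phi\otimes\Psi)=\Qss(\Phi)+\Qss(\Psi).\label{add}
\end{gather}

\begin{definition}
The \emph{conditional coherent information} of $\Phi$ at a state
$\rho_{AF}$ is
$$J(\rho_{AF},\Phi)=H(B|F)-H(E|F).$$
\end{definition}

We will use the following reformulation of (\ref{fixed}).

\begin{proposition}\label{sym}
For every channel $\Phi$ and input state $\rho$,
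$$
\Qss(\rho,\Phi)=\sup_{\rho_{AFG}}
\tfrac12\,[\,J(\rho_{AF},\Phi)+J(\rho_{AG},\Phi)\,],
$$
where the supremum is over all extensions $\rho_{AFG}$ of $\rho$.
\end{proposition}

\begin{proof}
Let $G$ purify $\rho_{ARF}$. Every extension $\rho_{AFG}$ of $\rho$ is
obtained in this way. The systems $EF$ and $BG$ are the outputs of
complementary channels with input $AFG$ and reference $R$. So
(\ref{identity}) gives $I(R:EF)=2H(R)-I(R:BG)$. Since the state of
$RBEFG$ is pure,
\begin{align*}
I(R:BF)-I(R:EF)&=[I(R:BF)-H(R)]+[I(R:BG)-H(R)]\\
&=[H(BF)-H(EG)]+[H(BG)-H(EF)].
\end{align*}
Regrouping the four terms proves the assertion.
\end{proof}

\section{Conditional entropies associated with a game}

A \emph{game} $\G$ consists of positive integers $m,\ell$, two functions
$q_1,q_2$ on $\{0,1\}^m$, and nonempty sets
$\mathcal W_s\subseteq\{0,1\}^\ell\times\{0,1\}^\ell$ indexed by
$s\in\{0,1\}^m$. A referee chooses the seed $s$ uniformly and sends the
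questions $q_1(s)$ and $q_2(s)$ to two players. They reply with $a$ and
$b$ and win if $(a,b)\in\mathcal W_s$. The value $\val(\G)$ is the
supremum of the winning probability over strategies in which the players
measure the two parts of a finite-dimensional bipartite state.

Call $\G$ \emph{perfect} if on some space $\mathbb C^N$ there are
projective measurements $\{P^{1,q}_a\}_a$ and $\{P^{2,q}_b\}_b$, indexed
by the questions, such that for every $s$
\begin{equation}\label{perfect}
\begin{gathered}
[P^{1,q_1(s)}_a,P^{2,q_2(s)}_b]=0\quad\text{for all }a,b,\\
P^{1,q_1(s)}_aP^{2,q_2(s)}_b=0\quad\text{for }(a,b)\notin\mathcal W_s.
\end{gathered}
\end{equation}

\begin{theoremA}[Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}]
There is an algorithm which assigns to each Turing machine $\mathcal M$
a game $\G$ with the following properties. If $\mathcal M$ halts on the
empty input, then $\G$ is perfect. Otherwise $\val(\G)\le1/2$.
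\end{theoremA}

\begin{remark}
In the halting case \cite[Section 12]{JNVWY} provides a
finite-dimensional strategy of value $1$ which is projective, consistent
and commuting (``PCC''). Consistency implies that its projectors commute
with the reduced state of a player. Restricting them to the support of
that state gives (\ref{perfect}).

Our convention $\mathcal W_s\ne\emptyset$ is harmless. If it fails for
the game constructed in \cite{JNVWY}, then $\mathcal M$ does not halt.
The algorithm may then output instead the game in which each player must
guess the other's independent uniform bit.
\end{remark}

Given a game, let $X$ be a classical system with the set of values
$$
\mathcal X=\{(s,a,b,u):\ s\in\{0,1\}^m,\ (a,b)\in\mathcal W_s,\
u\in\{0,1\}^\ell\},
$$
and let $S$ be its first component. Define a classical channel from $X$
to $Y=(T,W)$, where $T=(i,s')$, as follows. Choose $i\in\{0,1,2,3\}$
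uniformly.
\begin{itemize}
\item If $i=1$, choose $s'$ uniformly among the seeds with
$q_1(s')=q_1(s)$, and put $W=a\oplus u$.
\item If $i=2$, choose $s'$ uniformly among the seeds with
$q_2(s')=q_2(s)$, and put $W=b\oplus u$.
\item If $i=0$ or $i=3$, choose $s'$ uniformly among all seeds, and put
$W=u$.
\end{itemize}
Thus $T$ consists of $m+2$ bits. It is generated from $S$ alone, and it is
uniform when $S$ is uniform. The mask $u$ will serve to make the whole of
$Y$ uniform.

\begin{definition}
For a classical-quantum state
$\rho_{XF}=\sum_xp(x)\proj{x}\otimes\rho_x$ put
$$L(\rho_{XF})=2H(S|F)-H(Y|F).$$
Let $L_\G(p)$ be the supremum of $L$ over such states with the given
distribution $p$ and arbitrary $F$, and let $L_\G=\sup_pL_\G(p)$.
\end{definition}

Roughly speaking, $L$ is large when $F$ carries no information about the
seed and yet supplies the answer to either question once that question is
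revealed.

\begin{proposition}\label{game}
For every game $L_\G\le m-2$. Moreover:
\begin{enumerate}[1)]
\item if $\G$ is perfect, then $L_\G=m-2$;
\item if $\val(\G)\le1/2$, then $L_\G\le m-2-2^{-9}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a classical-quantum state $\rho_{XF}$ introduce the nonnegative
numbers
$$\alpha=m-H(S|F),\qquad\beta=H(W|TF).$$
The channel $S\to T$ maps $\tau_S$ to $\tau_T$. By (\ref{deficit}) and
monotonicity of the relative entropy, $m+2-H(T|F)\le\alpha$. Hence
\begin{equation}\label{upper}
L(\rho_{XF})=2(m-\alpha)-H(T|F)-\beta\le m-2-(\alpha+\beta),
\end{equation}
which gives the first assertion.

1) Take $\Hs_F=\mathbb C^N\otimes\mathbb C^{2^\ell}$ and
\begin{equation}\label{honest}
\rho_{XF}=\frac1{2^{m+\ell}N}\sum_{(s,a,b,u)\in\mathcal X}
\proj{s,a,b,u}\otimes P^{1,q_1(s)}_aP^{2,q_2(s)}_b\otimes\proj{u}.
\end{equation}
By (\ref{perfect}), for each $s$ the products in this sum are projectors
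adding up to the identity. Therefore (\ref{honest}) is a state and
$\rho_{SF}=\tau_S\otimes\tau_F$. It follows that $H(S|F)=m$ and
$H(T|F)=m+2$.

The second factor of $F$ determines $u$. Given $T=(i,s')$ with
$i\in\{1,2\}$, the measurement $P^{i,q_i(s')}$ on the first factor
determines the answer of player $i$ without error. Thus $\beta=0$ and
$L(\rho_{XF})=m-2$.

Since $u$ is uniform and independent of $(s,a,b,T)$, the variable $Y$ is
uniform. We note for later use that the state (\ref{honest}) therefore
satisfies
\begin{equation}\label{honest-info}
I(Y:F)=\ell.
\end{equation}

2) By (\ref{upper}) it suffices to show that the existence of a state
with $\alpha+\beta\le2^{-9}$ implies $\val(\G)>1/2$. For such a state let
$$
\omega_{sab}=\sum_up(s,a,b,u)\rho_{(s,a,b,u)},\qquad
\omega_s=\sum_{a,b}\omega_{sab}.
$$
Formula (\ref{deficit}) and Pinsker's inequality give
$$\sum_s\|\omega_s-2^{-m}\rho_F\|_1\le\sqrt{2\alpha}\le2^{-4}.$$

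Regard $a,b,u$ and $q_i=q_i(S)$ as classical systems. For $i=1,2$ the
seed $s'$ determines $q_i$, and given $q_i$ it is independent of $XF$.
Consequently,
\begin{align*}
4\beta&=H(a\oplus u|q_1F)+H(b\oplus u|q_2F)+2H(u|F)\\
&\ge H(a|q_1F)+H(b|q_2F).
\end{align*}
The inequality follows from strong subadditivity, since $a$ is a function
of $(a\oplus u,u)$ and $b$ is a function of $(b\oplus u,u)$.

The optimal probability of guessing a classical variable $Z$ from a
system $C$ equals $2^{-H_{\min}(Z|C)}$ \cite{KRS}, and
$H_{\min}(Z|C)\le H(Z|C)$. The optimal error is therefore at most
$H(Z|C)$. So there are measurements on $F$, indexed by $q_1$ and by $q_2$
respectively, which guess $a$ and $b$ with errors satisfying
$e_1+e_2\le4\beta\le2^{-7}$. Lemma \ref{round} in the Appendix now yields
$$\sqrt{1-\val(\G)}\le\tfrac14+(2+\sqrt3)\,2^{-7/2}<0.6.$$
Hence $\val(\G)>1/2$.
\end{proof}

\section{Reduction to a pair of complementary channels}

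The channels $X\to S$ and $X\to Y$ are not complementary. To produce
classical outputs one discards a third system, whereas in
Proposition \ref{sym} every system must go either to the receiver or to
the environment.

We deal with the third system by encrypting it with a quantum one-time pad
\cite{AMTW}. The receiver gets the ciphertext and the environment gets
the key. The key must be part of the input, so the sender is free to
choose it badly. Two further branches of the channel cancel any gain from
doing so.

Let $U\colon\Hs_X\to\Hs_{B_0}\otimes\Hs_{E_0}\otimes\Hs_D$ be an
arbitrary isometry, where $X$ is now a quantum system. Enlarging $D$ if
necessary, assume that it consists of $n$ qubits. For a state $\rho_{XF}$
put
$$j(\rho_{XF})=H(B_0|F)-H(E_0|F),$$
evaluated after applying $U$. Let $K$ consist of $2n$ qubits, whose basis
vectors $\ket k$ label the $4^n$ Pauli operators $\sigma_k$ on $D$. With
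the input system $A=XK$, define three isometries
$V_r\colon\Hs_A\to\Hs_{B_r}\otimes\Hs_{E_r}$:
\begin{enumerate}[1)]
\item $V_1$ applies $U$ and then the unitary
$\sum_k\sigma_k\otimes\proj k$ on $DK$; here $B_1=B_0D$ and $E_1=E_0K$;
\item $V_2$ is the identity, with $B_2=XK$ and one-dimensional $E_2$;
\item $V_3$ separates the input into $B_3=K$ and $E_3=X$.
\end{enumerate}
Put $\Hs_B=\bigoplus_{r=1}^3\Hs_{B_r}$ and
$\Hs_E=\bigoplus_{r=1}^3\Hs_{E_r}$. Let $\Phi_U$ be the channel defined
by the isometry $(V_1+V_2+V_3)/\sqrt3$ from $\Hs_A$ to
$\Hs_B\otimes\Hs_E$.

\begin{proposition}\label{reduction}
For every state $\rho_{XKF}$,
\begin{equation}\label{J-bound}
J(\rho_{XKF},\Phi_U)\le n+\tfrac13\,j(\rho_{XF}).
\end{equation}
Equality holds if $\rho_{XKF}=\rho_{XF}\otimes\tau_K$.
\end{proposition}

\begin{proof}
Both outputs contain the index $r$. The states of $BF$ and $EF$ are
therefore block diagonal, with three blocks of weight $1/3$, and
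$$
J(\rho_{XKF},\Phi_U)=\tfrac13(J_1+J_2+J_3),\qquad
J_r=H(B_r|F)-H(E_r|F).
$$
Measure the defect of the key in the input state by
$$\kappa=2n-H(K|XF)=H(\rho_{XKF}\|\rho_{XF}\otimes\tau_K).$$
For the last two branches we have
\begin{equation}\label{two}
\begin{aligned}
J_2+J_3&=H(XK|F)+H(K|F)-H(X|F)\\
&=H(K|XF)+H(K|F)\le4n-\kappa.
\end{aligned}
\end{equation}

Consider the first branch. The unitary on $DK$ does not change the states
of $B_0F$ and $E_0F$, so these are the states appearing in
$j(\rho_{XF})$. Subadditivity gives
\begin{equation}\label{B1}
H(B_0D|F)\le H(B_0|F)+n.
\end{equation}
The channel $XK\to E_0K$ of this branch maps $\rho_{XF}\otimes\tau_K$ to
$\rho_{E_0F}\otimes\tau_K$. Indeed, for each fixed $k$ the encryption
acts only on $D$, which is traced out. By (\ref{deficit}) and
monotonicity of the relative entropy, the actual output satisfies
$2n-H(K|E_0F)\le\kappa$, that is,
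\begin{equation}\label{E1}
H(E_0K|F)\ge H(E_0|F)+2n-\kappa.
\end{equation}
Thus $J_1\le j(\rho_{XF})-n+\kappa$. Adding (\ref{two}) cancels $\kappa$
and proves (\ref{J-bound}).

If $\rho_{XKF}=\rho_{XF}\otimes\tau_K$, then $\kappa=0$, and (\ref{two})
and (\ref{E1}) are equalities. Averaging over all Pauli operators leaves
$B_0DF$ in the state $\rho_{B_0F}\otimes\tau_D$, so (\ref{B1}) is an
equality as well.
\end{proof}

We apply this to a game $\G$. Let $\Hs_X$ have the orthonormal basis
$\{\ket x\}_{x\in\mathcal X}$, and let $w(y|x)$ be the channel $X\to Y$
of Section 3. Write $s(x)$ for the seed contained in $x$, and let $\bot$
be an additional basis label. Define
$$
U\ket x=\sqrt{\tfrac23}\,\ket{s(x)}_{B_0}\ket\bot_{E_0}\ket{x,\bot}_D
+\sum_y\sqrt{\tfrac{w(y|x)}3}\,\ket\bot_{B_0}\ket y_{E_0}\ket{x,y}_D,
$$
where $D$ is embedded in $n$ qubits. Denote the channel $\Phi_U$ by
$\Phi_\G$.

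\begin{corollary}\label{exact}
Let $p$ be a distribution on $\mathcal X$ and
$\rho_p=\sum_xp(x)\proj x\otimes\tau_K$. Then
$$
\Qss(\rho_p,\Phi_\G)=n+\tfrac19L_\G(p),\qquad
\Qss(\Phi_\G)=n+\tfrac19L_\G.
$$
\end{corollary}

\begin{proof}
The system $D$ contains a copy of $x$. Hence $j(\rho_{XF})$ depends only
on the classical-quantum state $\hat\rho_{XF}$ obtained by measuring $X$.
In terms of this state,
$$
H(B_0|F)=h_2(\tfrac13)+\tfrac23H(S|F),\qquad
H(E_0|F)=h_2(\tfrac13)+\tfrac13H(Y|F).
$$
Thus $j(\rho_{XF})=\frac13L(\hat\rho_{XF})$. By Propositions \ref{sym}
and \ref{reduction},
$$\Qss(\rho,\Phi_\G)\le n+\tfrac19L_\G(p)$$
for every input $\rho$ on which measurement of $X$ has the distribution
$p$.

Conversely, given $\rho_{XF}=\sum_xp(x)\proj x\otimes\rho_x$, consider the
extension
$$
\rho_{XKFG}=\sum_xp(x)\proj x\otimes\tau_K\otimes\rho_x\otimes\rho_x
$$
of $\rho_p$. The equality case of Proposition \ref{reduction} applies to
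both $F$ and $G$. So
$\Qss(\rho_p,\Phi_\G)\ge n+\frac19L(\rho_{XF})$. Taking suprema and using
(\ref{ssw}) completes the proof.
\end{proof}

\section{Uncomputability of the capacity}

\begin{theorem}\label{main}
There is an algorithm which, given a Turing machine $\mathcal M$ and a
positive integer $c$, produces a finite-dimensional channel $\Phi$ and an
integer $v$ such that
$$
\begin{array}{ll}
\Qss(\Phi)=v&\text{if $\mathcal M$ halts on the empty input},\\[2pt]
\Qss(\Phi)\le v-c&\text{otherwise}.
\end{array}
$$
Consequently, no algorithm approximates $\Qss$ within any fixed additive
error.
\end{theorem}

\begin{proof}
Construct the game $\G$ of Theorem A and the channel $\Phi_\G$. The
construction is effective and the isometry has algebraic entries. Put
$$
t=9\cdot2^9c,\qquad\Phi=\Phi_\G^{\otimes t},\qquad
v=t\left(n+\frac{m-2}9\right).
$$
By additivity (\ref{add}) and Corollary \ref{exact},
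$\Qss(\Phi)=t(n+L_\G/9)$. Proposition \ref{game} gives the two
alternatives. An approximation with error less than $c/2$ would
distinguish them and hence decide the halting problem.
\end{proof}

This answers the question about auxiliary dimensions.

\begin{corollary}\label{dim}
Fix any $\varepsilon\ge0$. There is no computable function $f$ such that,
for every channel whose input, output and environment have dimensions at
most $N$, either of the restrictions
$$
d\le f(N)\qquad\text{or}\qquad\dim\Hs_R,\ \dim\Hs_F\le f(N)
$$
lowers the corresponding supremum in (\ref{ssw}) by at most
$\varepsilon$. Nor is there an algorithm producing, for every channel, a
sequence of rational upper bounds converging to $\Qss$.
\end{corollary}

\begin{proof}
With bounded dimensions, one maximizes a linear combination of entropies
over a compact set of matrices. The entropy has an explicit modulus of
continuity, so a finite search approximates this maximum to any precision.
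A function $f$ as above would give an approximation of $\Qss$ within
$\varepsilon+1$, contrary to Theorem \ref{main}.

For the channel of Theorem \ref{main}, a convergent sequence of upper
bounds falls below $v$ if and only if $\mathcal M$ does not halt. An
algorithm producing such sequences would make the set of nonhalting
machines recursively enumerable.
\end{proof}

In particular, no effectively given hierarchy of semidefinite upper
bounds converges to $\Qss$ on all channels.

\section{On other formulas with an auxiliary quantum system}

Consider a classical memoryless channel $\Gamma(z|\xi,s)$ with input
$\xi$, output $z$ and a state $s$ drawn uniformly and independently at
each use. The sender knows the states, either all in advance
(\emph{noncausally}) or as they occur (\emph{causally}). The receiver does
not know them. Without entanglement, the two capacities are given by the
computable formulas of Gel'fand and Pinsker \cite{GP} and of Shannon
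\cite{S}.

Denote by $C_{ea}^{\,nc}(\Gamma)\ge C_{ea}^{\,c}(\Gamma)$ the
corresponding classical capacities when the sender and the receiver share
unlimited entanglement. Dupuis' theorem \cite{D} gives
\begin{equation}\label{dupuis}
C_{ea}^{\,nc}(\Gamma)=\sup\,[\,I(Z:F)-I(S:F)\,].
\end{equation}
The supremum is over joint states of the input, $S$ and an arbitrary
system $F$, with $\rho_S=\tau_S$. The theorem is stated in \cite{D} for
the assisted quantum capacity, which is half of (\ref{dupuis}) by
teleportation and superdense coding. For a classical channel one may
take the input and $S$ to be classical, because measuring them preserves
$I(Z:F)$ and does not increase $I(S:F)$.

\begin{proposition}\label{state}
There is an algorithm which, given a Turing machine $\mathcal M$,
produces a classical channel $\Gamma$ with rational transition
probabilities and an integer $\ell$ with the following properties. If
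$\mathcal M$ halts on the empty input, then
$C_{ea}^{\,c}(\Gamma)=C_{ea}^{\,nc}(\Gamma)=\ell/2$. Otherwise both
capacities are at most $\ell/2-2^{-10}$.
\end{proposition}

\begin{proof}
Take the game of Theorem A. The state of $\Gamma$ is the seed $s$, and
its input is a triple $(a,b,u)$. If $(a,b)\notin\mathcal W_s$, the channel
first replaces this pair by a fixed element of $\mathcal W_s$. In either
case it obtains some $x\in\mathcal X$ and generates $Y$ from it. The
output $Z$ equals $Y$ with probability $1/2$ and is an erasure symbol
otherwise.

For any classical-quantum state in (\ref{dupuis}) we have
$I(Z:F)=\frac12I(Y:F)$ and $H(Y)\le m+2+\ell$. Hence
\begin{align*}
I(Z:F)-I(S:F)&\le\tfrac12[m+2+\ell-H(Y|F)]-[m-H(S|F)]\\
&=\tfrac12[\ell+L(\rho_{XF})-(m-2)].
\end{align*}
Proposition \ref{game} gives the required upper bounds in both cases.

Suppose now that $\G$ is perfect. Define a channel $\Psi$ with input space
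$\mathbb C^N\otimes\mathbb C^{2^\ell}$ as follows. On learning the current
state $s$, the sender performs the measurement
$$
\bigl\{(P^{1,q_1(s)}_aP^{2,q_2(s)}_b)^{\top}\otimes\proj u\bigr\}_{a,b,u}
$$
and feeds its outcome into $\Gamma$. This channel is memoryless and is
implemented causally. A maximally entangled input produces exactly the
state (\ref{honest}), so $I(\tau,\Psi)=\ell/2$ by (\ref{honest-info}).
The entanglement-assisted classical capacity of $\Psi$ equals
$\max_\rho I(\rho,\Psi)$ \cite{BSST}. Therefore
$C_{ea}^{\,c}(\Gamma)\ge\ell/2$.
\end{proof}

We turn to two characteristics of states. The first is the quantity
$\Qss(\rho,\Phi)$ of (\ref{fixed}). It is the optimal rate of the quantum
one-time pad \cite{BO} for the tripartite pure state obtained by applying
$V$ to a purification of $\rho$. The second is the \emph{quantum intrinsic
information} of a state $\rho_{ABE}$,
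$$I(A:B\!\downarrow\!E)=\inf_{\Lambda\colon E\to F}I(A:B|F),$$
where the infimum is over all quantum channels on $E$. It is an upper
bound on the secret key rate \cite{CEHHOR}.

\begin{proposition}\label{states}
Neither $\Qss(\rho,\Phi)$ nor $I(A:B\!\downarrow\!E)$ can be approximated
to arbitrary prescribed precision by an algorithm. For the intrinsic
information this holds already when $\rho_{ABE}$ is a classical
distribution with rational probabilities.
\end{proposition}

\begin{proof}
First we show that $L_\G(p)$ is not computable from $\G$ and a rational
distribution $p$. Let $\|p-p'\|_1\le\delta\le1/2$. Use the same conditional
states $\rho_x$ for $p$ and $p'$ and apply the Alicki--Fannes inequality
\cite{AF}, which does not involve $\dim\Hs_F$. This gives
$$|L_\G(p)-L_\G(p')|\le4\delta(3m+\ell+2)+6h_2(\delta).$$
An algorithm for $L_\G(p)$, applied to a sufficiently fine finite net of
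rational distributions, would therefore approximate $L_\G$ within
$2^{-11}$. This is impossible by Theorem A and Proposition \ref{game}.

The assertion about $\Qss(\rho,\Phi)$ now follows from Corollary
\ref{exact}.

For the intrinsic information, let $E=X$ have the distribution $p$ and let
$k$ be an independent uniform string of $m$ bits. Toss an independent coin
and put
$$
(A,B)=\begin{cases}
\bigl((0,k),\,(0,k\oplus S)\bigr)&\text{with probability }2/3,\\
\bigl((1,Y),\,(1,Y)\bigr)&\text{with probability }1/3.
\end{cases}
$$
The channels on $E$ produce precisely the classical-quantum states
$\rho_{XF}$ with distribution $p$. For each of them,
$$I(A:B|F)=h_2(\tfrac13)+\tfrac23[m-H(S|F)]+\tfrac13H(Y|F).$$
Hence $I(A:B\!\downarrow\!E)=h_2(\frac13)+\frac13[2m-L_\G(p)]$, which
proves the remaining assertion.
\end{proof}

\begin{remark}
If only classical channels on $E$ are allowed, the intrinsic information
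of a distribution is computable, since the output alphabet need not be
larger than the input alphabet \cite{CRW}. Thus uncomputability in
Proposition \ref{states} is caused by the quantum auxiliary system alone.
\end{remark}

\begin{remark}
For a pure state $\rho_{ABE}$ the intrinsic information is twice the
squashed entanglement of $\rho_{AB}$. The states used above are mixed, and
our argument does not decide whether the squashed entanglement is
computable.
\end{remark}

\section{Appendix}

The following lemma is a version of the standard soundness argument for
oracularized games (cf.\ \cite{JNVWY}). We prove it in the form used in
Section 3.

\begin{lemma}\label{round}
Let $\G$ be a game, and let $\omega_{sab}$, $(a,b)\in\mathcal W_s$, be
positive operators on $\Hs_F$ with total trace $1$. Put
$\omega_s=\sum_{a,b}\omega_{sab}$ and $\omega=\sum_s\omega_s$. Let
$\{M^q_a\}_a$ and $\{N^q_b\}_b$ be measurements on $\Hs_F$, and put
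\begin{gather*}
\delta=\sum_s\|\omega_s-2^{-m}\omega\|_1,\\
e_1=1-\sum_{s,a,b}\Tr M^{q_1(s)}_a\omega_{sab},\qquad
e_2=1-\sum_{s,a,b}\Tr N^{q_2(s)}_b\omega_{sab}.
\end{gather*}
Then
$$\sqrt{1-\val(\G)}\le\sqrt\delta+(2+\sqrt3)\sqrt{e_1+e_2}.$$
\end{lemma}

\begin{proof}
Adjoin an ancilla of dimension $2^\ell$ in a fixed pure state. By
Naimark's theorem all the measurements can then be made projective,
without changing $\delta,e_1,e_2$. Inside a sum over $s$ we abbreviate
$M_a=M^{q_1(s)}_a$ and $N_b=N^{q_2(s)}_b$. The symbol $\sum'$ denotes
summation over all $s$ and all $(a,b)\notin\mathcal W_s$, and
$\|\cdot\|_2$ is the Hilbert--Schmidt norm.

Let the players share the vector
$\sum_i\sqrt\omega\,\ket i\otimes\ket i$ and use the measurements $M^q$
and $(N^q)^\top$. Their losing probability is
$$\lambda={\sum}'\,\bigl\|M_a\sqrt{2^{-m}\omega}\,N_b\bigr\|_2^2.$$
We have
$$
M_a\sqrt{2^{-m}\omega}\,N_b
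=M_a\bigl(\sqrt{2^{-m}\omega}-\sqrt{\omega_s}\bigr)N_b
+M_a[\sqrt{\omega_s},N_b]+M_aN_b\sqrt{\omega_s}.
$$
The triangle inequality and orthogonality of the projectors give
$\sqrt\lambda\le\sqrt{\lambda_1}+\sqrt{\lambda_2}+\sqrt{\lambda_3}$,
where
\begin{gather*}
\lambda_1=\sum_s\bigl\|\sqrt{2^{-m}\omega}-\sqrt{\omega_s}\bigr\|_2^2,
\qquad
\lambda_2=\sum_{s,b}\bigl\|[\sqrt{\omega_s},N_b]\bigr\|_2^2,\\
\lambda_3={\sum}'\,\bigl\|M_aN_b\sqrt{\omega_s}\bigr\|_2^2.
\end{gather*}
The Powers--St{\o}rmer inequality
$\|\sqrt\rho-\sqrt\sigma\|_2^2\le\|\rho-\sigma\|_1$ gives
$\lambda_1\le\delta$.

To estimate $\lambda_2$, consider the positive semidefinite form
$\langle A,B\rangle_s=\Tr A\sqrt{\omega_s}B\sqrt{\omega_s}$ on Hermitian
operators. It is nonnegative when $A,B\ge0$. Since
$\sum_a\omega_{sab}\le\omega_s$, we can write
$$
\sum_a\omega_{sab}=\sqrt{\omega_s}\,C_{sb}\sqrt{\omega_s},\qquad
0\le C_{sb}\le I.
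$$
Then
$$
\sum_{s,b}\langle C_{sb},C_{sb}\rangle_s
\le\sum_{s,b}\langle I,C_{sb}\rangle_s=1,\qquad
\sum_{s,b}\langle N_b,C_{sb}\rangle_s=1-e_2.
$$
By the Cauchy--Schwarz inequality,
$\sum_{s,b}\langle N_b,N_b\rangle_s\ge(1-e_2)^2$. Therefore
$$\lambda_2=2-2\sum_{s,b}\langle N_b,N_b\rangle_s\le4e_2.$$

Finally, $\|M_aN_b\sqrt{\omega_s}\|_2^2$ is linear in
$\omega_s=\sum_{a',b'}\omega_{sa'b'}$. Each pair $(a',b')$ in this sum is
winning, and so differs from every pair $(a,b)$ occurring in $\lambda_3$.
The terms with $b\ne b'$ contribute at most $e_2$. The terms with $b=b'$
and $a\ne a'$ contribute at most
$$
\sum_{s,a',b'}\bigl\|(I-M_{a'})N_{b'}\sqrt{\omega_{sa'b'}}\bigr\|_2^2
\le2e_1+2e_2,
$$
as is seen by writing $N_{b'}=I-(I-N_{b'})$. Thus
$\lambda_3\le3(e_1+e_2)$. The three estimates, together with
$1-\val(\G)\le\lambda$, prove the lemma.
\end{proof}

\end{document}
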